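\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\ld}{\mathcal{L}_a}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Soliton resolution for the energy-critical NLS]{Soliton resolution for the radial energy-critical NLS with inverse-square potential near the Hardy constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

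\begin{abstract}
We prove soliton resolution for the focusing quintic equation $iu_t=-\Delta u+a|x|^{-2}u-|u|^4u$ on $\R^3$, for all $a$ in a fixed interval $(-\frac14,-\frac14+\nu_0^2]$. Every radial solution that stays bounded in $\dot H^1$ decomposes, in $\dot H^1$ and continuously in time, into radiation and at most one modulated ground state. There is no restriction on the size of the solution. Both global solutions and type II blowup are covered.
\end{abstract}
\maketitle

\noindent{\small\textbf{Key Words:} Nonlinear Schr\"odinger equation; soliton resolution; inverse-square potential.\\
\textbf{AMS Classification:} 35Q55, 35B40, 35B44.}

\section{Introduction}

For $a>-\frac14$, let $\ld$ be the Friedrichs extension of $-\Delta+a|x|^{-2}$ on $\R^3$, and put
$$\nu:=\sqrt{\tfrac14+a}.$$
This paper is about the long-time behavior of radial solutions to the focusing energy-critical equation
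\begin{equation}\label{nls}
(i\partial_t-\ld)u=-|u|^4u.
\end{equation}
A \emph{solution} is a radial function $u\in C_t\dot H^1_x$ that satisfies \eqref{nls} in distributions. No spacetime bound is assumed.

Killip, Miao, Visan, Zhang, and Zheng \cite{KMVZZ} proved scattering for the defocusing counterpart of \eqref{nls} when $\nu>\frac15$. For the focusing equation with $a<0$, they showed that the variational threshold is set by the static solution
$$W_a(x)=(12\nu^2)^{\frac14}\Bigl[\frac{|x|^{2\nu-1}}{1+|x|^{4\nu}}\Bigr]^{\frac12}.$$
The dynamics up to this threshold have since been studied in \cite{Yang,YZZ}. For $a=0$, scattering below the ground state is due to Kenig and Merle \cite{KM} in the radial case; see \cite{SZ,CH1} for general data. Radial dynamics at and slightly above the threshold are treated in \cite{DM,MMYZZ,NR}.

Far above the threshold, the soliton resolution conjecture predicts that bounded radial solutions split into radiation and rescaled copies of $W_a$. The analogous statement is known for the radial energy-critical wave equation \cite{DKM,JL}, also with certain inverse-square potentials \cite{LMZ}. Among Schr\"odinger-type models, it is known for equations with a self-dual structure \cite{KKO,KK} or with dissipation \cite{Yin}. For non-integrable pure-power NLS, the large-data results known to us, such as \cite{Tao}, leave the localized part of the solution unidentified. Without radial symmetry, resolution into fixed profiles can fail \cite{CH2}.

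We prove the conjecture for \eqref{nls} on an interval of coupling constants.

\begin{theorem}[Soliton resolution]\label{T:main}
There is an absolute constant $\nu_0>0$ such that the following holds for $0<\nu\le\nu_0$. Let $u$ be a solution on $[0,T^*)$, $T^*\le\infty$, with $\sup_t\|u(t)\|_{\dot H^1}<\infty$. Then there exist $\iota\in\{0,1\}$, $u^*\in\dot H^1(\R^3)$, $\lambda(t)>0$, and $\theta(t)\in\R$ such that
$$\lim_{t\to T^*}\bigl\|u(t)-u_{\rm rad}(t)-\iota\, e^{i\theta(t)}\lambda(t)^{-\frac12}W_a\bigl(\tfrac{\cdot}{\lambda(t)}\bigr)\bigr\|_{\dot H^1}=0.$$
If $T^*=\infty$, then $u_{\rm rad}(t)=e^{-it\ld}u^*$ and $\lambda(t)^2=o(t)$. If $T^*<\infty$, then $u_{\rm rad}(t)=u^*$ and $\lambda(t)^2=o(T^*-t)$.
\end{theorem}

The constant $\nu_0$ is not computed, and the theorem does not reach $a=0$. Its point is that $\nu_0$ does not depend on the solution. This rests on the following bound, which says that a long-lived solution has small amplitude, however large its energy.

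\begin{theorem}[Universal amplitude bound]\label{T:amp}
For each $\eta>0$ there is $\nu(\eta)>0$ with the following property. Given $0<\nu\le\nu(\eta)$ and $M<\infty$, there exists $T$ such that every solution on $|t-t_0|\le TL^2$ with $\|u\|_{L^\infty_t\dot H^1_x}\le M$ obeys
$$\int_{L\le|x|\le2L}\bigl||x|^{\frac12}u(t_0,x)\bigr|^{16}\frac{dx}{|x|^3}\le\eta^{16}.$$
\end{theorem}

The proof of Theorem~\ref{T:main} has three parts. Write $w=r^{1/2}u$ and $s=\log r$.

In Section~\ref{S:small} we show that an amplitude which is small, but large compared with a power of $\nu$, must improve. Near the origin, time averages of $w$ follow the ODE $w''-\nu^2w+|w|^4w=0$. Its orbits of positive Hamiltonian do not decay, so they are incompatible with finite energy. The difficulty is that waves could lower the Hamiltonian gradually, over a number of scales on which we have no bound. A maximum principle shows that they cannot.

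In Section~\ref{S:large} we exclude large amplitudes. A ring of large amplitude is accelerated toward the origin, as a Morawetz identity with a singular negative weight shows. It could still be held up by high-frequency waves. We remove those waves that cross the ring without being reflected and count the others. The count has no room to spare, because the quintic power is mass-critical in the radial direction.

In Section~\ref{S:mor} we prove, for small amplitudes, a Morawetz inequality that controls $u_t$ and so is compatible with static solutions. Section~\ref{S:end} deduces Theorem~\ref{T:main}.

Several devices are borrowed. Frequency-localized Morawetz inequalities come from \cite{CKSTT}, and our time-dependent cutoff is in the spirit of the dissipation wavenumber of \cite{CS}. Tracking a principal eigenvalue is inspired by \cite{Per}, and the point selection in Section~\ref{S:large} is the doubling argument of \cite{PQS}. The functional in Section~\ref{S:mor} combines an analogue of the third-order conserved quantity of the cubic NLS on the line \cite{ZS} with a function of the dilation generator, as in Mourre theory \cite{Mou}. Lemma~\ref{L:ss} is the mass transport argument of \cite[\S6]{KMVZZ}.

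\section{Preliminaries}

Throughout, $0<\nu<\frac12$. Unless indicated, implicit constants depend neither on $\nu$ nor on the solution. We write $f(z)=|z|^4z$, $\langle y,z\rangle=\Re\int\bar yz$, and $\delta_hz=z(\cdot+h)-z$. The $L^p_{\rm ul}$ norm is the supremum of the $L^p$ norms over unit intervals. The usual Littlewood--Paley projections $P_{\le k}$ and $P_k$ on $\R$ have symbols supported in $|\xi|\le2k$ and $k/2\le|\xi|\le2k$. Finally, $S_h$ is convolution with $h^{-1}\phi(\cdot/h)$, where $\phi$ is a smooth probability density supported in $[-\frac1{10},\frac1{10}]$.

With $w(t,s)=e^{s/2}u(t,e^s)$ and $v(t,r)=ru(t,r)$, equation \eqref{nls} takes the forms
\begin{gather}
ie^{2s}w_t+Z[w]=0,\qquad Z[w]:=w_{ss}-\nu^2w+f(w),\label{weq}\\
iv_t+v_{rr}=F(v):=ar^{-2}v-r^{-4}f(v).\label{veq}
\end{gather}
We have $\|u\|_{\dot H^1}\sim\|w\|_{H^1(\R)}$ and $\|u\|_2\sim\|e^sw\|_2$. Scaling becomes translation in $s$, and $W_a$ becomes $W(s)=(3\nu^2)^{1/4}\operatorname{sech}^{1/2}(2\nu s)$.

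\subsection{Local theory}
By \cite[\S2]{BPST}, $|x|^{-1}(\ld-\mu)^{-1}|x|^{-1}$ is bounded on $L^2$, uniformly for $\mu\notin[0,\infty)$. By Kato's theory \cite{Kato}, solutions of $ie^{2s}z_t+z_{ss}-\nu^2z=G$ therefore obey
\begin{equation}\label{kato}
\|z\|_{\mathcal Y}:=\|e^sz\|_{L^\infty_tL^2_s}+\|z\|_{L^2_{t,s}}\lesssim_\nu\|e^sz(t_0)\|_2+\|G\|_{L^2_{t,s}}.
\end{equation}
Small $\nu$ is outside the local theory of \cite{KMVZZ}. Part (i) below provides solutions for a dense set of data. Only part (ii) is used later.

\begin{lemma}\label{L:local}
{\upshape(i)} Solutions are determined by their initial data. They exist locally in time for all radial $u_0\in\dot H^1$ with $\ld u_0-f(u_0)\in L^2$.

{\upshape(ii)} Locally in the interior of its time interval, every solution satisfies $w\in H^{1/2}_tL^2_s$ and $e^{-s}Z[w]\in L^2_tH^{-1}_s$.
\end{lemma}

\begin{proof}
Constants here may depend on $\nu$ and $w$. Given $c>0$, we have $|w|^4\le c+Ce^s$ on an $H^1$-neighborhood of any compact set. Hence \eqref{kato} gives, on compact time intervals,
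\begin{equation}\label{lip}
\|w_1-w_2\|_{\mathcal Y}\lesssim\|e^s(w_1-w_2)(t_0)\|_2
\end{equation}
for any two solutions. This proves uniqueness.

For existence, map $w$ to the linear solution $z$ with data $w_0$ and $G=-f(w)$. Suppose $w(0)=w_0$, $w$ is $H^1$-close to $w_0$, and $\|w_t\|_{\mathcal Y}\le B$. If $B$ is large and the interval is short, then \eqref{kato} applied to $z_t$ gives $\|z_t\|_{\mathcal Y}\le B$. Subtracting the equations at times $t$ and $t'$ and pairing with $z(t)-z(t')$ gives $\|z(t)-z(t')\|_{H^1}^2\lesssim B^2|t-t'|$. The map thus preserves the set defined by these two bounds, and it contracts the $\mathcal Y$ distance.

For (ii), we have $w\in L^2_tH^1_s$ and $e^{2s}w_t\in L^2_tH^{-1}_s$. Expanding in a cosine series in time yields $e^s(w-w(t_0))\in H^{1/2}_tL^2_s$. So for almost every $t_0$, the function $\tau^{-2}\|e^s(w(t_0+\tau)-w(t_0))\|_2^2$ is integrable near $\tau=0$. Applying \eqref{lip} to $w$ and its time translates gives $w\in H^{1/2}_tL^2_s$. It follows that $Z\in H^{1/2}_tH^{-2}_s$ and $e^{-2s}Z=-iw_t\in H^{-1/2}_tL^2_s$, locally in time. We conclude by Plancherel in time and the inequality $\|e^{-s}Z\|_{H^{-1}}^2\lesssim\|Z\|_{H^{-2}}\|e^{-2s}Z\|_2$.
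\end{proof}

\subsection{Norms on annuli}
In this subsection and the next, we use only that $v$ is a weakly continuous solution of \eqref{veq} in $r>0$ with $w\in L^\infty_tH^1_s$.

Fix $0\le\varphi\in C_c^\infty(\frac12,2)$ with $\sum_{L\in2^\Z}\varphi(r/L)=1$. Write $L'\approx L$ if $L'$ is dyadic and $L/4\le L'\le4L$. Set
$$v_L(t,r)=L^{-\frac12}v(t,Lr),\qquad z_L=\varphi v_L,\qquad\tilde v_L=\sum_{L'\approx L}\varphi(Lr/L')\,v_L.$$
Thus $\tilde v_L=v_L$ on $[\frac14,4]$. For $k\ge1$, define
$$b_k(h)=hk^{\frac12}+k^{\frac1{20}}h^{\frac9{20}},\qquad N_k(z)=k^{-\frac14}\|P_{\le\sqrt k}\,z\|_\infty+\sup_{0<h\le1}\frac{\|\delta_hz\|_2}{b_k(h)}.$$
Roughly, $N_k(z_L)\le1$ says that the nonlinear time scale on the annulus $r\sim L$ is at least $L^2/k$. On functions supported in $[\frac12,2]$, $N_1$ is equivalent to the $B^{9/20}_{2,\infty}$ norm, and so controls the $L^{16}$ and $H^{1/4}$ norms. By Bernstein, $N_k(z)\le1$ implies
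\begin{equation}\label{bern}
\|P_{>\sqrt k}\,z\|_2\lesssim1,\qquad\|z\|_4\lesssim k^{\frac14},\qquad\|P_{\le j}z\|_\infty\lesssim k^{\frac14}+(kj)^{\frac1{20}}\quad(j\ge\sqrt k).
\end{equation}
In particular,
\begin{equation}\label{Nscale}
N_{k'}(z)\lesssim(k/k')^{\frac1{20}}N_k(z)\qtq{for}k'\ge k.
\end{equation}

Let $\Lambda_L(t)$ be the supremum of $1$ and of all $k\ge1$ such that $N_k(z_{L'}(t))\ge1$ for some $L'\approx L$. Define $K_L\ge\Lambda_L$ by
$$K_L(t)^{-1}=\inf_{t'}\bigl\{\Lambda_L(t')^{-1}+L^{-2}|t-t'|\bigr\}.$$
Then $K_L^{-1}$ is $L^{-2}$-Lipschitz. For $0<h\le1$, put
\begin{align*}
\alpha_L(t,h)&=\sum_{L'\approx L}\Bigl(h^{\frac12}\|z_{L'}\|_2+h^{-\frac1{20}}\sup_{0<h'\le h}(h')^{-\frac9{20}}\|\delta_{h'}z_{L'}\|_2\Bigr),\\
\beta_L(t,h)&=h^{-\frac12}\|\delta_h^2\tilde v_L\|_2\lesssim\alpha_L(t,h),\\
e_L(t,h)&=1_{\{hK_L\le1\}}(hK_L)^{\frac45}\alpha_L(t,h)+1_{\{hK_L\ge\frac14\}}\beta_L(t,h).
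\end{align*}
Note that $h\beta_L\lesssim e_L$. Note also that if $\sigma$ is small and $N_1(z_{L'}(t'))\le\sigma$ for all $L'\approx L$ and $|t'-t|\le L^2$, then
\begin{equation}\label{quiet}
K_L(t)=1\qtq{and}e_L(t,h)\lesssim\sigma h^{\frac34}.
\end{equation}

\begin{lemma}[Nonlinear estimate]\label{L:NL}
Let $L=1$ and drop this subscript. If $hK\le1$, then $h\alpha^4\lesssim(hK)^{4/5}$ and, for $2\le q\le10$,
\begin{gather}
\|\tilde v-S_h\tilde v\|_q\lesssim h^{\frac1q}\alpha,\qquad\|S_h\tilde v\|_{H^1}+\|\partial_hS_h\tilde v\|_2\lesssim h^{-\frac12}\alpha,\label{moll}\\
\|\delta_h^2F(\tilde v)\|_2+\|S_hF(\tilde v)-F(S_h\tilde v)\|_2\lesssim h^{-\frac12}(hK)^{\frac45}\alpha.\label{NL}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{moll} follow from the definition of $\alpha$ and Bernstein, since $\frac9{20}>\frac25$. Let $V=h^{-1}(hK)^{4/5}$. As $N_K(z_{L'})\le1$ for $L'\approx1$, \eqref{bern} gives
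$$\|S_h\tilde v\|_\infty^4+\alpha^4\lesssim K+(K/h)^{\frac15}\lesssim V.$$
Hence $\|F(\tilde v)-F(S_h\tilde v)\|_2\lesssim h^{1/2}(V\alpha+\alpha^5)$ and $\|\partial_rF(S_h\tilde v)\|_2\lesssim h^{-1/2}V\alpha$. These imply \eqref{NL}.
\end{proof}

\subsection{Following waves toward the origin}

\begin{lemma}\label{L:prop}
Let $h=1/k$ be dyadic, with $hK_L(t)\le\frac18$ for $L\in\{\frac12,1,2\}$. Then
$$k^{\frac12}\|P_kz_1(t)\|_2\lesssim e_1(t,h)+\sum_{h\le L\le8}\Bigl(k\int_{|t'-t|\le8h}e_L(t',h/L)^2\,dt'\Bigr)^{\frac12}.$$
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
$$\chi(t',r)=\sum_{h\le L\le8}\varphi(r/L)\chi_0\bigl(hK_L(t')/L\bigr),\qquad y=\chi\,\delta_h^2v.$$
Then $\chi(t,\cdot)=1$ on $[\frac12,2]$, and so
$$\|P_kz_1(t)\|_2\lesssim\|P_k\delta_h^2z_1(t)\|_2\lesssim\|P_k(\varphi y(t))\|_2+h^{\frac32}\alpha_1(t,h).$$
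The last term is acceptable. We bound the other by duality. Let $\phi_0$ be a unit vector in $L^2$ with frequencies in $[k/2,2k]$ or in $[-2k,-k/2]$, and let $\phi(t')=e^{i(t'-t)\partial_r^2}(\varphi\phi_0)$. Follow $\phi$ for a time $8h$, in the time direction in which it moves to the left. By nonstationary phase, $\phi$ is $O(h^{10})$ in $H^1(r>4)$ throughout, and in $H^1(r>0)$ once $|t'-t|\ge4h$. By Plancherel in time,
$$\|\phi\|_{L^2_{t,r}(r\sim L)}+h\|\phi_r\|_{L^2_{t,r}(r\sim L)}\lesssim(hL)^{\frac12}.$$

Pair the equation for $y$ with $\phi$ and average the terminal time over $4h\le|t'-t|\le8h$. The terminal term is acceptable because $(h/L)\beta_L\lesssim e_L$, and so is the region $r\ge8$. After an integration by parts, it remains to bound
$$\iint_{r\le8}\chi|\delta_h^2F(v)||\phi|+|\delta_h^2v|\bigl((|\chi_t|+|\chi_{rr}|)|\phi|+2|\chi_r||\phi_r|\bigr).$$
By the rescaled form of \eqref{NL}, the piece of $\chi\delta_h^2F(v)$ at scale $L$ has $L^2_r$ norm $O((hL)^{-1/2}e_L)$. The derivatives of $\chi$ are sums of pieces supported where $L/2\le r\le2L$ and $hK_L/L\ge\frac14$. For these pieces,
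$$|\chi_t|+|\chi_{rr}|\lesssim(hL)^{-1},\qquad|\chi_r|\lesssim L^{-1},\qquad\|\delta_h^2v\|_{L^2(L/2,2L)}\le(hL)^{\frac12}e_L.$$
So scale $L$ contributes $O((\int e_L^2\,dt')^{1/2})$, as required.
\end{proof}

\section{Improving small amplitudes}\label{S:small}

Fix $A=2^{10}$.

\begin{proposition}\label{P:small}
There is $\eta_0>0$ such that the following holds if $0<\sigma\le\eta_0$ and $\nu\le\sigma^3$. Any solution with $N_1(z_L(t))\le\sigma$ for all $L\le A$ and $|t|\le A^2$ obeys $N_1(z_1(0))\le A^{-100}\sigma$.
\end{proposition}

We deduce this from the next lemma.

\begin{lemma}\label{L:core}
Consider a sequence of parameters $0\le\mu\le\eps\to0$ and of solutions $w\in C([-1,1];H^1)$ to
\begin{equation}\label{weps}
w_{ss}+ie^{2s}w_t=-\eps^2g(w),\qquad g(w)=f(w)-\mu w.
\end{equation}
Suppose $w(t)$ is bounded in $(L^{16}\cap H^{1/4})(s-1,s)$, uniformly in $t$, in $s\le2$, and along the sequence. Then $w\to0$ in distributions on $(-\frac12,\frac12)\times(-\infty,2)$.
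\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:small}]
Take counterexamples with $\sigma\to0$. Lemma~\ref{L:core} applies to $w/\sigma$, with $\eps=\sigma^2$ and $\mu=\nu^2/\sigma^4$. As $w_t/\sigma$ is locally bounded in $H^{-2}$, we obtain $z_1(0)/\sigma\to0$ in distributions. By Lemma~\ref{L:prop} and \eqref{quiet}, $z_1(0)/\sigma$ is bounded in $B^{1/2}_{2,\infty}$. It therefore tends to zero in the norm $N_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:core}]
\textbf{Step 1:} Averaging in time.

Let $\ell(s)=\eps^{-4}e^{2s}$. For $\phi\in W^{1,1}(\R)$ supported in $[-1,1]$ and $s\le0$, we claim
\begin{equation}\label{test}
\Bigl|\int\phi w\,dt\Bigr|+\eps^{-1}\Bigl|\int\phi w_s\,dt\Bigr|\lesssim\|\phi\|_1+\ell(s)\|\phi'\|_1.
\end{equation}
Normalize the right side to be $1$. On $(-\infty,s]$, the function $\int\phi w\,dt$ is $O(1)$ in $L^1_{\rm ul}$, and by \eqref{weps} its second derivative is $O(\eps^2)$ in $L^1_{\rm ul}$. Interpolation on $[s-\eps^{-1},s]$ proves \eqref{test}.

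Define $s_*$ by $\ell(s_*)=\eps$, and fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac34,\frac34]$. For $s\le s_*$, set
$$D=\ell\partial_t,\qquad T=e^{D^2/4},\qquad X=(q,p)=\bigl(T(\chi w),\ \eps^{-1}T(\chi w_s)\bigr).$$
By \eqref{test}, $|D^jX|\lesssim_j1$ for $j\ge0$. Since $w\in C_tH^1$, the same argument shows that for fixed $\eps$,
\begin{equation}\label{decay}
X\to0\qtq{and}DX\to0\qtq{as}s\to-\infty,\quad\text{uniformly in }t.
\end{equation}
As $\partial_sT=D^2T$, for $|t|\le\frac12$ we have
\begin{equation}\label{sys}
q_s=\eps p+D^2q,\qquad p_s=-\eps g(q)+D^2p-i\eps^3Dq-\eps\cR,
\end{equation}
where $\cR=T(\chi g(w))-g(q)+O(\ell^{10})$. Here and below, $O(\ell^{10})$ denotes Gaussian tails caused by $\chi$, measured in $L^2$ on unit $s$-intervals.

\textbf{Step 2:} The functional.

Fix $\kappa\in(0,1)$. A constant $0<c\le\kappa$ will be chosen in Step~5; all other constants are independent of $c$. The vector field $\mathcal V=(p,-g(q))$ has the first integrals
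$$J=\Im(\bar qp)\qtq{and}\Phi=|p|^2+\tfrac13|q|^6-\mu|q|^2+c^2J^2.$$
To cancel the term $i\eps^3Dq$ in \eqref{sys}, we use a corrector. Define the one-form $\gamma_0\cdot(\dot q,\dot p)=\nabla_p\Phi\cdot i\dot q$. Cut off $\mathcal V$ and $\gamma_0$ outside a ball containing the range of $X$, and let
$$\gamma=\int_{-\infty}^0e^{2\tau}(e^{\eps\tau\mathcal V})^*\gamma_0\,d\tau.$$
For small $\eps$, this form is bounded in $C^2$ and satisfies $2\gamma+\eps\operatorname{Lie}_{\mathcal V}\gamma=\gamma_0$. Put
$$\Psi=\Phi(X)+\eps^3\gamma(X)\cdot DX-c^3|Dq|^2,\qquad\mathcal G(s,\psi)=\int\Psi\psi^2-C_0(D\psi)^2\,dt.$$
The large constant $C_0$ depends only on the bounds assumed in the lemma. Let $\Lambda$ be the supremum of $\mathcal G$ over $s\le s_*$ and real $\psi\in H^1_0(-\frac12,\frac12)$ with $\|\psi\|_2=1$. We will prove that
\begin{equation}\label{goal}
\Lambda<\kappa\quad\text{for all small }\eps.
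\end{equation}

Suppose instead that $\Lambda\ge\kappa$ along a subsequence. By \eqref{decay}, the supremum is attained at some $(s_0,\psi)$. Write $\ell_0=\ell(s_0)$, $\theta=\frac1{100}$, and
$$\varpi(s)=e^{\theta(s-s_0)}\min(1,\ell_0e^{-2s})^3,\qquad\|G\|_*^2=\int_{-\infty}^{s_0}\!\int\psi^2|G|^2\,dt\,\varpi\,ds.$$
Note that $\varpi=e^{\theta(s-s_0)}$ for $s\le s_0$. We use the finite nonnegative quantities
\begin{gather*}
\cP=\int_{-\infty}^{s_0}\|D\psi\|_2^2\,\varpi\,ds\sim\ell_0^2\|\psi'\|_2^2\gtrsim\ell_0^2,\qquad\cE=\int_{-\infty}^{s_0}\bigl(\Lambda-\mathcal G(s,\psi)\bigr)\varpi\,ds,\\
\cF=\|DX\|_*^2+\cP,\qquad\cD=\|Dp\|_*^2+\bigl\||q|^2Dq\bigr\|_*^2.
\end{gather*}

\textbf{Step 3:} Recovering $w$ from its averages.

Let $y=\psi w$. Let $k_j$ be the kernel of $D^jT$. Applying \eqref{test} to $\phi(t')=k_j(t-t')\chi(t')(\psi(t')-\psi(t))$ and using Young's inequality, we get
\begin{equation}\label{comm}
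\|D^jTy-\psi D^jq\|_{L^2_t}+\|\eps^{-1}D^jTy_s-\psi D^jp\|_{L^2_t}\lesssim_j\|D\psi\|_2.
\end{equation}
Take the Fourier transform in time, with $i\partial_t$ corresponding to $\omega$. Then
\begin{equation}\label{ode}
\hat y''+\omega e^{2s}\hat y=\hat G,\qquad G=-\eps^2\psi g(w)+ie^{2s}\psi'w.
\end{equation}
Put $\ell_s=\min(\ell(s),\ell_0)$, $m=\min(1,\ell_s|\omega|)$, and
$$\rho(s)^2=\int m^2\|\hat y(\omega)\|^2_{H^{1/4}(s-1,s)}\,d\omega\lesssim1.$$
By Plancherel, the weight $m^2$ amounts to averaging the squared time differences with steps up to $\ell_s$. Using $H^{1/4}\subset L^4$ and the $L^{16}$ bound on $w$, we find
\begin{equation}\label{src}
\int m^2\|\widehat{\psi g(w)}\|^2_{L^2(s-1,s)}\,d\omega\lesssim\rho(s)^2+\ell_s^2\|\psi'\|_2^2.
\end{equation}
We claim that
\begin{equation}\label{side}
\int_{-\infty}^1\rho^2\varpi\,ds\lesssim\eps^{-\frac12}\cF.
\end{equation}

The range $0\le s\le1$ contributes $O(\varpi(0))=O(\ell_0^2)$. For the rest, fix $\omega$. Let $x=|\omega|^{1/2}e^s$, and let $s_\omega$ be the largest $s\le s_0$ with $\ell(s)|\omega|\le1$. By \eqref{comm},
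\begin{equation}\label{data}
\iint_{s\le s_\omega}m^2\bigl(|\hat y|^2+|\hat y'|^2\bigr)\varpi\,ds\,d\omega\lesssim\cF.
\end{equation}
For $s\ge s_\omega$, the weight $m$ does not depend on $s$. Put $\mathsf E=|\hat y|+\langle x\rangle^{-1}|\hat y'|$. For $s_\omega-1\le s_1\le s_\omega\le s\le0$,
\begin{equation}\label{bessel}
\langle x\rangle^{\frac12}\mathsf E(s)\lesssim\langle s-s_1\rangle\mathsf E(s_1)+\int_{s_1}^1\mathsf k(s-s')|\hat G(s')|\,ds'+e^{-\sqrt{|\omega|}/2}\|\hat y\|_{L^2(0,1)},
\end{equation}
where $\mathsf k(\tau)=\langle\tau\rangle$ for $\tau\ge0$ and $\mathsf k(\tau)=e^{10\tau}$ for $\tau<0$.

When $\omega>0$, or when $x\le1$, this is variation of constants from $s_1$ with Bessel functions of order zero. When $\omega<0$, let $I=I_0(x)$ and $K=K_0(x)$, viewed as functions of $s$. If $Y''-x^2Y=H$ and $Y$ vanishes for large $s$, then
\begin{equation}\label{wron}
KY'-K'Y=-\int_s^\infty KH\,ds'\qtq{and}(IY'-I'Y)'=IH.
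\end{equation}
Moreover, $Y=I(KY'-K'Y)-K(IY'-I'Y)$, and likewise for $Y'$ with prefactors $I',K'$. Take for $Y$ the product of $\hat y$ and a cutoff that equals $1$ for $s\le\frac12$ and $0$ for $s\ge1$. Integrating the second identity from $x=1$ proves \eqref{bessel} for $x\ge1$. The cutoff produces the last term, after an integration by parts.

Beyond $s_\omega+2\log\frac1\eps$, either $\langle x\rangle^{-1/2}$ or $\varpi$ decays exponentially. Hence
$$\varpi(s)\langle x(s)\rangle^{-\frac12}\lesssim\eps^{-4\theta}e^{-\theta(s-s')}\varpi(s')\qtq{for}s_\omega-1\le s'\le s.$$
Also $\varpi(s)\le e^{6(s'-s)}\varpi(s')$ for $s'\ge s$. The $H^{1/4}$ norm on a unit interval is $O(\langle x\rangle^{1/4}\sup\mathsf E)$. Now average \eqref{bessel} in $s_1$ and apply Schur's test, \eqref{src}, and \eqref{data}. This yields
$$\int\rho^2\varpi\lesssim\eps^{-4\theta}\Bigl(\cF+\eps^4\int\rho^2\varpi+\|\psi'\|_2^2\int(\ell_s^2+e^{4s})\varpi\Bigr).$$
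The last term in parentheses is $O(\eps^{-2\theta}\cP)$, so \eqref{side} follows.

In the Taylor expansion of $g(w)$ about $q$, the linear term has Gaussian average $O(\ell^{10})$. Moreover, for $s\le s_0$,
$$\|\psi\,(w(\cdot-\tau)-q)\|_{L^2_tL^4(s-1,s)}\lesssim\langle\tau/\ell\rangle\bigl(\rho(s)+\|D\psi\|_2\bigr)\qtq{for}|\tau|\le\tfrac14.$$
So H\"older and \eqref{side} give
\begin{equation}\label{rey}
\int_{-\infty}^{s_0}\!\int\psi^2|\cR|\,dt\,\varpi\,ds+\|\cR\|_*^2\lesssim\eps^{-\frac12}\cF.
\end{equation}
Next, compute the $s$-derivatives of $\|\psi DX\|_2^2$ and $\|\psi D^2q\|_2^2$ from the parabolic system \eqref{sys}, moving the derivative off $\cR$. Integrate against $\varpi$ over $s\le s_0$. The boundary terms at $s_0$ have a favorable sign, and we obtain
\begin{equation}\label{par}
\|D^2X\|_*^2+\|D^3q\|_*^2\lesssim\cF.
\end{equation}

\textbf{Step 4:} Coercivity. We show that for each $\tau>0$ and all small $\eps$,
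\begin{equation}\label{coer}
\|D^2q\|_*^2\le\tau\cF+C_{\tau,\kappa}\bigl(\cD+\|DJ\|_*^2+\cE+\cP\bigr).
\end{equation}
This compensates for the degeneracy of $\cD$ at $q=0$. It holds because the time spectrum of $q$ is essentially one-sided.

Let $U=\Lambda-\Psi$. For each $s\le s_0$, the form $\mathsf q(\phi)=\int C_0(D\phi)^2+U\phi^2$ is nonnegative on $H^1_0$, and $\mathsf q(\psi)=\Lambda-\mathcal G(s,\psi)$. Write
$$\|U\psi\|_2^2=\mathsf q(\psi,U\psi)-C_0\langle D\psi,D(U\psi)\rangle.$$
Since $|DU|\lesssim|DX|+|D^2X|$, Cauchy--Schwarz for $\mathsf q$ and \eqref{par} give
\begin{equation}\label{U}
\|U\|_*^2\lesssim\cE+\cP+\sqrt{(\cE+\cP)\cF}.
\end{equation}

Define
$$M_j^\pm=\int_{-\infty}^{s_0}\int_{\pm\omega>0}|\ell\omega|^j|\widehat{Ty}|^2\,d\omega\,\varpi\,ds,\qquad M_j=M_j^++M_j^-.$$
By \eqref{comm} and \eqref{par}, $M_2+M_4+M_6\lesssim\cF$. So for $B>1$, the frequencies with $\ell|\omega|\notin[B^{-1},B]$ contribute $O(\cF/B)$ to $M_3^-$. For the other negative frequencies, $x\sim_B\eps^2$, and the first identity in \eqref{wron} gives
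$$|\hat y|\lesssim_B|\hat y'|\log\tfrac1\eps+\int_s^1K_0\bigl(B^{-\frac12}\eps^2e^{s'-s}\bigr)|\hat G(s')|\,ds'+\ell^{10}\|\hat y\|_{L^2(0,1)}.$$
By \eqref{comm}, the first term contributes $o(1)\cF$. So does the nonlinear part of $G$, by \eqref{src}, \eqref{side}, and Schur's test. The part $ie^{2s}\psi'w$ gives a term of $L^2_\omega$ norm $O_B(\|D\psi\|_2)$. Thus
\begin{equation}\label{Mminus}
M_3^-\lesssim\cF/B+C_B\bigl(\cP+o(1)\cF\bigr).
\end{equation}

By Plancherel and \eqref{comm}, up to an error $O(\sqrt{\cP\cF})$,
$$|M_3^+-M_3^-|=\Bigl|\iint\psi^2\Im(\overline{Dq}\,D^2q)\,dt\,\varpi\,ds\Bigr|.$$
Choose a smooth function $\chi_1(p)$ such that $\chi_1|p|^2=1$ outside a small ball, whose radius depends on $\kappa$. Since $\Lambda\ge\kappa$, we have $1\lesssim_\kappa|q|^2+|U|$ when $p$ lies in this ball. So the part of the integral with the factor $1-\chi_1|p|^2$ is $O_\kappa((\cD^{1/2}+\|U\|_*)\cF^{1/2})$.

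For the other part, write $\bar pDq=a_1+ia_2$. Then $a_2=\Im(\bar qDp)-DJ$ and
$$|p|^2\Im(\overline{Dq}\,D^2q)=a_1Da_2-a_1\Im(\overline{Dp}\,Dq)-a_2\Re(\bar pD^2q).$$
Integrating the first term by parts and using \eqref{par}, we arrive at
$$|M_3^+-M_3^-|^2\lesssim_\kappa\cF\bigl(\cD+\|DJ\|_*^2+\|U\|_*^2+\cP\bigr).$$
Together with \eqref{U}, \eqref{Mminus}, and $M_4\le M_3^{2/3}M_6^{1/3}$, this proves \eqref{coer}.

\textbf{Step 5:} The maximum principle.

Since $\mathcal G(s_0,\psi)=\Lambda$, integration by parts gives
\begin{equation}\label{max}
\theta\cE+\int_{-\infty}^{s_0}\bigl(-\partial_s\mathcal G(s,\psi)\bigr)\varpi\,ds=0.
\end{equation}
We bound the integral from below, one term at a time. The term $C_0(D\psi)^2$ contributes $4C_0\cP$.

In $-\partial_s\int\psi^2\Phi$, the field $\mathcal V$ drops out, and $\eps\cR$ contributes $o(1)\cF$ by \eqref{rey}. The diffusion gives $\int\psi^2\nabla^2\Phi(DX,DX)+2\psi D\psi\,D\Phi$. Here
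\begin{gather*}
\nabla^2\Phi(DX,DX)\ge|Dp|^2+2|q|^4|Dq|^2+2c^2|DJ|^2-(Cc^4+2\mu)|Dq|^2,\\
|D\Phi|\lesssim|Dp|+|q|^2|Dq|+c^2|DJ|+\mu|Dq|.
\end{gather*}
So the diffusion contributes at least $\frac12\cD+c^2\|DJ\|_*^2-Cc^4\|Dq\|_*^2-C\cP-o(1)\cF$.

Write $X_s=\eps\mathcal V+Y$. Then $\|Y\|_*^2\lesssim\cF$ and
$$\partial_s(\gamma\cdot DX)=\gamma_0\cdot DX+(\nabla\gamma\,Y)\cdot DX+\gamma\cdot DY.$$
The first term, multiplied by $\eps^3$, cancels the contribution of $-i\eps^3Dq$ to $\partial_s\Phi$. After an integration by parts, the other two contribute $O(\eps^3\cF)$.

Lastly, $\partial_s\|\psi Dq\|_2^2=4\|\psi Dq\|_2^2+2\langle\psi^2Dq,\eps Dp+D^3q\rangle$. So the term $c^3|Dq|^2$ contributes at least $c^3(4\|Dq\|_*^2-C\|D^2q\|_*^2-C\cP)-o(1)\cF$.

The constants multiplying $\cP$ in these bounds do not depend on $C_0$. For $C_0$ large, \eqref{max} therefore yields
$$\theta\cE+\tfrac12\cD+c^2\|DJ\|_*^2+\cP+4c^3\|Dq\|_*^2\le Cc^3\|D^2q\|_*^2+Cc^4\|Dq\|_*^2+o(1)\cF.$$
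Insert \eqref{coer} with $\tau=1/C$, and then choose $c$ small. We get $c^3\cF\le o(1)\cF$. This is impossible, because $\cF\ge\cP>0$. Thus \eqref{goal} holds.

\textbf{Step 6:} Unique continuation.

Test \eqref{goal} with $s=s_*$ and $\psi=\sqrt2\cos\pi t$. As $\kappa$ is arbitrary, $q(\cdot,s_*)\to0$ in $L^6_{\rm loc}(-\frac12,\frac12)$. For $\phi\in C_c^\infty(-\frac12,\frac12)$, let $y_\phi(s)=\int\phi w\,dt$. By \eqref{test}, $y_\phi(s_*)\to0$ and $y_\phi'(s_*)=O(\eps)$. Also $y_\phi''=ie^{2s}y_{\phi'}+O(\eps^2)$ in $L^1_{\rm ul}$, and $|s_*|\sim\log\frac1\eps$. Every weak limit of the sequence thus satisfies
$$y_\phi(s)=i\int_{-\infty}^s(s-s')e^{2s'}y_{\phi'}(s')\,ds'.$$
Iterating gives $|y_\phi(s)|\le C^n(n!)^{-2}\|\phi^{(n)}\|_\infty$. So $y_\phi=0$ for all $\phi$ of Gevrey class $\frac32$. These test functions are dense, so the limit vanishes.
\end{proof}

\section{Precluding large amplitudes}\label{S:large}

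By scaling, Theorem~\ref{T:amp} follows from the next result.

\begin{theorem}\label{T:large}
Let $0<\eta\le\min(\eta_0,1)$. If $\nu$ is small depending only on $\eta$, then for each $M$ there is $T$ such that every solution on $[-T,T]$ with $\|w\|_{L^\infty_tH^1}\le M$ obeys $N_1(z_1(0))\le\eta$.
\end{theorem}

In this section, implicit constants may depend on $\eta$. We will choose a large dyadic $R$, and then a much larger power $Q$ of $A$, both depending only on $\eta$. Set $\eps=\eta Q^{-100}$ and assume $\nu\le\eps^3$.

Call $(t,L)$ \emph{bad} if $N_1(z_L(t))\ge\eta$. Iterating Proposition~\ref{P:small} gives the following implication:
\begin{equation}\label{near}
N_1(z_L(t))>\eps\implies\text{some $(t',L')$ with $L'\le QL$, $|t'-t|\le2Q^2L^2$ is bad.}
\end{equation}

Suppose that the theorem fails for some $\nu$ and $M$. Then for each $n$ there is a solution on $[-n,n]$ for which $(0,1)$ is bad. Starting from there, move from $(t,L)$ to a bad point $(t',L')$ with $L'<L$ and $|t'-t|\le nL^2/2$, for as long as one exists. This process stays in $[-n,n]$, and it stops because $w\in C_tH^1$. Rescale the last point to $(0,1)$ and pass to a subsequence. By Arzel\`a--Ascoli, each $z_L$ converges in $N_1$, locally uniformly in time.

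The limit solves \eqref{veq} for all $t\in\R$ and obeys $\|w\|_{L^\infty_tH^1}\le M$ and \eqref{near}. The point $(0,1)$ is bad, and in \eqref{near} we may require $L'\ge1$. We show that no such function exists.

\subsection{Counting concentration times}
Let $E_L(t)$ be the least $E\ge0$ such that
$$\|z_L\|_2^2+\|z_L\|_6^6\le\eps+E\qtq{and}\|\delta_hz_L\|_2^2\le\eps h+h^2E\quad\text{for }0<h\le1.$$
This measures the energy on the annulus, apart from waves that are small in $B^{1/2}_{2,\infty}$. Put $\tilde E_L=\sum_{L'\approx L}E_{L'}$. Then $E_L\le C(M)$ and
\begin{equation}\label{NE}
\alpha_L(t,h)^2\lesssim\eps+h\tilde E_L,\qquad N_k(z_L)\lesssim\eps^{\frac16}+(E_L/k)^{\frac16}+(E_L/k)^{\frac12}.
\end{equation}

\begin{lemma}\label{L:count}
Fix $\vartheta\in(0,1]$ and let $\eps$ be small depending on $\vartheta$. Let $\psi(t)=e^{-|t|/T}$ with $T\ge L^2$. Let $\mathcal J$ be the family of dyadic time intervals $J$ with $k:=L^2/|J|\ge1$ and $\sup_JN_k(z_L)\ge\vartheta$. Then
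$$\sum_{J\in\mathcal J}\sup_J\psi\lesssim_\vartheta L^{-2}\int\psi\tilde E_L\,dt.$$
\end{lemma}

\begin{proof}
Take $L=1$ and drop this subscript. Suppose that $N_k(z)\le1$ on an interval $I$ with endpoints $t_0,t_1$, in either order, and that $\mu:=\int_I(k+\tilde E)\,dt\le1$. We claim
\begin{equation}\label{growth}
N_k(z(t_1))\lesssim N_k(z(t_0))+\sqrt{\eps+\mu}.
\end{equation}

We have $iz_t+z_{rr}=\varphi F+\Gamma$, where $\Gamma=2\varphi'v_r+\varphi''v$ obeys $\|P_{\le j}\Gamma\|_2^2\lesssim\eps j+\tilde E$. Split $\tilde v=v'+v''$ at frequency $1+\tilde E$. Then $\|v'\|_{H^1}^2+\|v'\|_6^6\lesssim1+\tilde E$, and hence $\|v'\|_\infty^4+\|v'\|_{10}^5\lesssim1+\tilde E$. The function $v''$ is $O(1)$ in $B^{1/2}_{2,\infty}$, and so in $L^q$ for $2\le q<\infty$. Pointwise, with $\mathsf v=|\tilde v|+|\tilde v(\cdot+h)|$,
$$|\delta_h(\varphi F)|\lesssim(1+\mathsf v^4)(|\delta_hz|+h\mathsf v).$$
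By \eqref{bern}, $\|\delta_hz\|_{8/3}\lesssim b_k(h)^{1/2}k^{1/8}\le h^{-1/2}b_k(h)$, and $z=O_{L^\infty}(k^{1/4})+O_{L^2}(1)$. It follows that
$$\|\delta_h(\varphi F)\|_2\lesssim(\tilde E+h^{-\frac12})b_k(h)\qtq{and}\|\partial_tP_{\le\sqrt k}\,z\|_\infty\lesssim k^{\frac14}(k+\tilde E).$$
The second bound handles the first term in $N_k$.

Let $j_0\in[|I|^{-1},2|I|^{-1})$ be dyadic; then $j_0\ge k$. For $h\ge1/j_0$, the $L^2$ energy estimate from $t_0$ gives
$$\|\delta_hP_{\le j_0}z(t_1)\|_2\lesssim\bigl(N_k(z(t_0))+\sqrt{\eps+\mu}\,\bigr)b_k(h).$$
This extends to $h<1/j_0$, since $hj_0b_k(1/j_0)\le b_k(h)$. For dyadic $j>j_0$, start instead from a time $t'\in I$ with $|t'-t_1|\le1/j$ and $\tilde E(t')\le j\mu$. At that time $\|P_jz\|_2^2\lesssim(\eps+\mu)/j$, and we obtain
$$\|P_jz(t_1)\|_2\lesssim\sqrt{\eps+\mu}\;b_k(1/j)\lesssim\sqrt{\eps+\mu}\;k^{\frac1{20}}j^{-\frac9{20}}.$$
Summing over $j$ proves \eqref{growth}.

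Now let $c$ be a small multiple of $\vartheta$. By \eqref{NE}, $N_k\ge c$ implies $E\gtrsim k$. The intervals $J\in\mathcal J$ on which $N_k\ge c$ throughout are acceptable, because $\sum_kk1_{\{E\gtrsim k\}}\lesssim E$. Any other $J\in\mathcal J$ contains an interval $I$ on which $c\le N_k\le\vartheta$, with these two values taken at its endpoints. By \eqref{growth}, $\int_I\tilde E\gtrsim1$. By \eqref{Nscale}, each time satisfies $c\le N_k\le\vartheta$ for only $O_\vartheta(1)$ dyadic $k$. So the intervals $I$ have bounded overlap, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:large}}
\textbf{Step 1:} Selection of a scale.

Let $\cA_L$ be the set of $t$ such that $N_1(z_{L'}(t'))>\eps$ for some $L'\approx L$ and $|t'-t|\le L^2$. Outside $\cA_L$, \eqref{quiet} holds with $\sigma=\eps$. With $\psi=e^{-|t|/T}$, put
$$X_L=L^{-2}\int\psi E_L\,dt\le C(M)TL^{-2}.$$
For $L\ll1/Q$ the sets $\cA_L$ are empty, so Lemma~\ref{L:prop} gives $E_L\equiv0$. Hence $L^{-1/4}X_L$ attains its maximum. Since $(0,1)$ is bad, Lemma~\ref{L:count} shows that the maximum is $\gtrsim1$. So the maximizing $L$ obeys $L^{9/4}\le C(M)T$, and $T/L^2\to\infty$ as $T\to\infty$. After rescaling this $L$ to $1$, we have
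\begin{equation}\label{sel}
X_L\le L^{\frac14}X\quad\text{for all }L,\qquad0<X:=X_1<\infty,
\end{equation}
and the new $T$ is as large as we like compared with $R$ and $Q$. This is the last use of $M$.

For $L\le R$, we claim
\begin{equation}\label{Kint}
L^{-2}\int_{\cA_L}\psi K_L\,dt\lesssim Q^3L^{\frac14}X.
\end{equation}
By \eqref{near}, each point of $\cA_L$ is within $O(Q^2L^2)$ of a bad point of scale $O(QL)$. So Lemma~\ref{L:count} with $k=1$ and \eqref{sel} bound $L^{-2}\int_{\cA_L}\psi$ as required. If $K_L(t)\ge k\ge2$, then by \eqref{Nscale}, $N_{k/2}(z_{L'}(t'))\gtrsim1$ for some $L'\approx L$ and $|t'-t|\lesssim L^2/k$. So the same lemma bounds $\sum_{k\ge2}kL^{-2}\int_{\{K_L\ge k\}}\psi$. This proves \eqref{Kint}.

Define
$$h(t)^{-1}=R^{10}\max_{R^{-1}\le L\le R}K_L(t),\qquad\cA=\bigcup_{R^{-1}\le L\le R}\cA_L,$$
and $\Theta=\psi\cdot(1-R^{-3}\operatorname{dist}(t,\cA))_+$. Then $|\dot h|\le R^{-8}$ and $|\dot\Theta|\lesssim R^{-3}\psi$. Each $\cA_L$ is a union of intervals of length at least $L^2$, so \eqref{Kint} gives
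\begin{equation}\label{cost}
\eps\int_{\{\Theta>0\}}\psi\,\frac{dt}{h}\lesssim\eps R^CQ^3X\le R^{-10}X,
\end{equation}
once $Q$ is large.

\textbf{Step 2:} High frequencies. For a suitable constant $C_1$, let
$$\mathcal H(t)=\sum_{k\ge1/h(t)}k\bigl(k^{\frac12}\|P_kz_1(t)\|_2-C_1\eps\bigr)_+^2.$$
We show that
\begin{equation}\label{high}
\int\psi\mathcal H\,dt\lesssim R^{-\frac34}X.
\end{equation}
Summing over dyadic $h'\le\min(h_0,1)$, we have
\begin{equation}\label{esum}
\sum_{h'}\frac{e_L(t,h')^2}{h'}\lesssim\min(1,h_0K_L)^{\frac12}(\eps K_L+\tilde E_L).
\end{equation}
For the $\alpha_L$ term, this follows from \eqref{NE}. For the $\beta_L$ term, Plancherel gives
$$\sum_{h'\ge1/(4K_L)}(h')^{-2}\|\delta_{h'}^2\tilde v_L\|_2^2\lesssim K_L^2\sup_{h'\le1/K_L}\|\delta_{h'}\tilde v_L\|_2^2\lesssim\eps K_L+\tilde E_L.$$

Apply Lemma~\ref{L:prop}. By \eqref{quiet}, the times outside the sets $\cA_L$ contribute at most $C_1\eps$ in total. For the other times, use Cauchy--Schwarz in $L$ with weights $L^{1/2}$. When $L\ge1/R$, only steps $h'=1/(kL)$ with $h'K_L\le2R^{-9}$ occur. Thus \eqref{esum} yields
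$$\int\psi\mathcal H\,dt\lesssim\sum_{L\le8}L^{\frac12}\bigl(1_{\{L<1/R\}}+R^{-4}\bigr)L^{-2}\int_{\cA_L}\psi(\eps K_L+\tilde E_L)\,dt.$$
Now \eqref{high} follows from \eqref{sel} and \eqref{Kint}.

\textbf{Step 3:} Low frequencies. Let $y=S_{h(t)}v$. We show that
\begin{equation}\label{low}
\int\Theta\int_{1/4}^4|y_r|^2+|y|^2+|y|^6\,dr\,dt\lesssim R^{-\frac14}X.
\end{equation}
We have $iy_t+y_{rr}=F(y)+G$, where $G=S_hF(v)-F(y)+i\dot h\,\partial_hS_hv$. For $R^{-1}\le L\le R$ we have $hK_L/L\le R^{-9}$. So the rescaled form of Lemma~\ref{L:NL} and \eqref{NE} give
\begin{equation}\label{ann}
\int_{L/2}^{2L}|y_r|^2+\frac{|y|^2}{r^2}+\frac{|y|^6}{r^4}+R^{14}r^2|G|^2\,dr\lesssim\frac{\eps L}h+\tilde E_L.
\end{equation}
For a compactly supported weight $b(r)$, the momentum identity reads
\begin{align*}
\frac d{dt}\int b\,\Im(\bar yy_r)\,dr=\int&\,2b'|y_r|^2-\tfrac12b'''|y|^2+\frac{2ab}{r^3}|y|^2-\frac23\Bigl(b'+\frac{2b}r\Bigr)\frac{|y|^6}{r^4}\\
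&+\Re\bigl[G(2b\bar y_r+b'\bar y)\bigr]\,dr.
\end{align*}

Consider first $b=-r^{-\gamma}$ with $1\le\gamma\le\frac32$. The sextic term is positive, and so is the term containing $a<0$. The first two terms are coercive by Hardy's inequality, because
$$2\gamma\cdot\tfrac14(\gamma+2)^2-\tfrac12\gamma(\gamma+1)(\gamma+2)=\tfrac12\gamma(\gamma+2)>0.$$
These properties persist when $\gamma=-rb'/b$ varies slowly with $\log r$. So we may fix a weight $b_0$, equal to a negative multiple of $r^{-1}$ near $0$ and of $r^{-3/2}$ near $\infty$, for which the first line dominates
$$\int\frac{|b_0|}r\Bigl(|y_r|^2+\frac{|y|^2}{r^2}+\frac{|y|^6}{r^4}\Bigr)dr$$
on compactly supported functions.

Take $b=\chi^2b_0$, where $\chi$ is a standard cutoff to $[2/R,R/2]$ that equals $1$ on $[4/R,R/4]$, and apply Hardy's inequality to $\chi y$. Multiply the identity by $\Theta$ and integrate in time. The derivatives of $\chi$ produce errors only at $L\sim R^{\pm1}$. The errors from $G$ and $\dot\Theta$ carry a factor $R^{-1}$, since $L^2|\dot\Theta|\lesssim R^{-1}\psi$. By \eqref{ann}, the left side of \eqref{low} is therefore bounded by a multiple of
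$$\sum_{R^{-1}\le L\le R}\min(1,L^{-\frac12})\bigl(R^{-1}+1_{\{L\sim R^{\pm1}\}}\bigr)L^{-2}\int_{\{\Theta>0\}}\psi\Bigl(\frac{\eps L}h+\tilde E_L\Bigr)dt.$$
Now \eqref{low} follows from \eqref{sel} and \eqref{cost}.

\textbf{Step 4:} Conclusion. For $0<h'\le1$,
$$\|\delta_{h'}z_1\|_2^2\lesssim\eps^2h'+(h')^2\bigl(\mathcal H+\|\partial_rP_{\le2/h}z_1\|_2^2\bigr).$$
If $t\notin\cA$, then $h=R^{-10}$ and $N_1(z_1)\le\eps$. As $R^{20}\eps\ll1$, we get $E_1\lesssim\mathcal H$.

If $t\in\cA$, we use
$$\|\partial_rP_{\le2/h}z_1\|_2\lesssim\|\partial_rS_hz_1\|_2\lesssim\|y_r\|_{L^2(\frac14,4)}+\|v\|_{L^2(\frac14,4)}.$$
By Lemma~\ref{L:NL}, $\|\tilde v_1-S_h\tilde v_1\|_2^2+\|\tilde v_1-S_h\tilde v_1\|_6^6\lesssim R^{-7}\alpha_1^2$. Only the values of $v$ within $h$ of $[\frac12,2]$ matter here, so
$$E_1\lesssim\mathcal H+\int_{1/4}^4|y_r|^2+|y|^2+|y|^6\,dr+R^{-7}(\eps+\tilde E_1).$$
Integrating against $\psi$ and using \eqref{sel}, \eqref{cost}, \eqref{high}, and \eqref{low}, we obtain $X\lesssim R^{-1/4}X$. For large $R$ this contradicts $0<X<\infty$.\qed

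\section{A Morawetz inequality for the time derivative}\label{S:mor}

Write $Z=Z[w]$ and $\zeta=e^{-s}Z$, so that $w_t=ie^{-s}\zeta$. In this section, $D=-i\partial_s$ and $g(w)=f(w)-\nu^2w$. Set
\begin{equation}\label{ydef}
\cS=(9-\partial_s^2)^{-1},\qquad Y=\cS Z,\qquad y=w+Y=\cS\bigl(9w+g(w)\bigr).
\end{equation}
Thus $y$ is a smoothing of $w$ that leaves static solutions unchanged, and
\begin{equation}\label{Zy}
Z[y]=9Y+g(y)-g(w).
\end{equation}
Differentiating $Z$ in time gives
\begin{equation}\label{Zeq}
Z_t=(\partial_s^2-9)(ie^{-2s}Z)+e^{-s}G,
\end{equation}
where $G=(9+g'(w))\,i\zeta$. If $\|w\|_{H^1}\le M$, then $\|G\|_{H^{-1}}\le C(M)\|\zeta\|_{H^{-1}}$.

Let $m(z)=\int_0^z(1+\tau^2/9)^{-3/4}\,d\tau$. This function is odd, and it is bounded and holomorphic for $|\Im z|\le2$. Moreover,
\begin{equation}\label{msign}
\Im m(\xi+i)=\int_0^1\Re m'(\xi+i\tau)\,d\tau\sim\langle\xi\rangle^{-\frac32}.
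\end{equation}

\begin{lemma}\label{L:lin}
Let $Z\in C_tH^{-1}$ solve \eqref{Zeq} on a compact interval, for some $G\in L^2_tH^{-1}$. Then
\begin{equation}\label{lin}
\|Z\|_{L^\infty_tH^{-1}}+\|\zeta\|_{L^2_tH^{-3/4}}\lesssim\|Z(t_0)\|_{H^{-1}}+\|G\|_{L^2_tH^{-1}}.
\end{equation}
Let $n$ be a symbol of order $-2$ that is real on $\R$ and holomorphic for $|\Im z|\le2$. Put $n_1=(z^2+9)n$ and assume $\Im n_1(\xi+i)=O(\langle\xi\rangle^{-3/2})$. Then
\begin{equation}\label{mult}
\frac d{dt}\langle Z,n(D)Z\rangle=2\int\Im n_1(\xi+i)\,|\hat\zeta|^2\,d\xi+2\langle n(D)Z,e^{-s}G\rangle.
\end{equation}
\end{lemma}

\begin{proof}
For $e^{-2s}Z$, \eqref{Zeq} is the forced free Schr\"odinger equation on $\R^2$ in the sector of angular momentum three. So if the data and $G$ are test functions, the solution is Schwartz in $s$, and \eqref{mult} follows from $e^{-s}De^s=D-i$. Taking $n_1=1$ and $n_1=m$ gives \eqref{lin}. Both claims extend by density and uniqueness for the free equation.
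\end{proof}

\begin{proposition}\label{P:mor}
There is $\eta_1>0$ with the following property. Let $\nu\le\eta_1$ and $s_1\le\infty$. Let $w$ be a solution on an open interval $I$, with $\|w(t)\|_{H^1}\le M$ and $\|w(t)\|_{L^{16}_{\rm ul}(-\infty,s_1)}\le\eta_1$. If $s_1=\infty$ or $|I|<\infty$, then $\zeta\in L^2(I;H^{-3/4})$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{L:local} and~\ref{L:lin}, $\zeta\in L^2_{\rm loc}(I;H^{-3/4})$. With $J=\Im(\bar yy_s)$, define
$$\mathcal M_0[y]=\int\Im(\bar y_sy_{ss})+\bigl(\nu^2-\tfrac53|y|^4\bigr)J\,ds.$$
The gradient of the first term is $2iy_{sss}=2i\partial_s(Z[y]-g(y))$. Using the identity $(|y|^2)_s\,y=2|y|^2y_s-2iJy$, one checks that the multiples of $y_s$ cancel against those from the second term. Hence
\begin{equation}\label{grad}
\nabla\mathcal M_0=2i\partial_sZ[y]+O(|y|^3|J|).
\end{equation}
Let $m_0(z)=z(1+z^2/9)^{-2}$ and $n=(m-m_0)/z^2$. The functional
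$$\mathcal M=\mathcal M_0[y]+\langle Z,n(D)Z\rangle$$
is bounded by $C(M)$.

Assume first that $s_1=\infty$, and write $\|\zeta\|$ for the $H^{-3/4}$ norm. Then $\|e^{-s}Y\|_{H^{5/4}}\lesssim\|\zeta\|$ and $|y|+|y_s|\lesssim\eta_1$. By \eqref{Zy} and $J_s=\Im(\bar yZ[y])$,
$$\|e^{-s}(Z[y]-9Y)\|_2+\|e^{-s}J\|_2\lesssim\eta_1\|\zeta\|.$$
So \eqref{grad} becomes $\nabla\mathcal M_0=-18D\cS Z+G_1$, with $\|e^{-s}G_1\|_{H^{-1}}\lesssim\eta_1\|\zeta\|$.

The chain rule applies to $\mathcal M_0[y]$. Indeed, $e^{-s}\nabla\mathcal M_0\in L^2_{\rm loc}H^{-1}$ and $e^sy_t\in L^2_{\rm loc}H^1$. The Taylor remainder over a time step $\tau$ is $O_M(\|w(t+\tau)-w(t)\|_2^2)$, which is $o(\tau)$ in $L^1_{\rm loc}$ by Lemma~\ref{L:local}. Using $y_t=\cS(9+g'(w))w_t$ and \eqref{mult}, we find
$$\frac{d\mathcal M}{dt}=2\int\Im m(\xi+i)|\hat\zeta|^2\,d\xi+9\langle\cS G_1,w_t\rangle+\langle\Xi,g'(w)w_t\rangle,$$
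where $\Xi=\cS\nabla\mathcal M_0+2n(D)Z$. The second term is $O(\eta_1\|\zeta\|^2)$.

For the third term, note that $\|e^{-s}\Xi\|_{H^1}\lesssim\|\zeta\|$. Also $\|\Xi\|_{L^{16}_{\rm ul}}\lesssim\eta_1$, since $n(D)\partial_s^2$ has order zero and its kernel decays exponentially. Substitute $w_t=ie^{-2s}(9-\partial_s^2)Y$, integrate by parts, and use $w_s=y_s-Y_s$. This bounds the third term by a multiple of
$$\int e^{-2s}\Bigl[(\nu^2+|w|^4)(|\Xi|+|\Xi_s|)(|Y|+|Y_s|)+|w|^3|\Xi|(|y_s|+|Y_s|)|Y_s|\Bigr]ds.$$
By H\"older on unit intervals and $H^{5/4}\subset W^{1,4}$, this is $O(\eta_1\|\zeta\|^2)$. In view of \eqref{msign}, $\frac d{dt}\mathcal M\gtrsim\|\zeta\|^2$ for small $\eta_1$. The claim follows.

Now let $s_1<\infty$. As the kernels decay exponentially, the smallness of $y$, $y_s$, and $\Xi$ still holds for $s\le s_2$, where $s_2=s_2(M,s_1)$. For $s\ge s_2$, the $H^1$ norms of $e^{-s}Y$, $e^{-s}\Xi$, $e^{-s}Z[y]$, and $e^{-s}J$ are at most $C(M,s_1)$. Splitting each estimate above at $s_2$ gives $\frac d{dt}\mathcal M\ge c\|\zeta\|^2-C(M,s_1)$. This suffices when $|I|<\infty$.
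\end{proof}

\section{Soliton resolution}\label{S:end}

Fix $\nu_0\le\min(\eta_1,\frac16)$ so small that Theorem~\ref{T:large} applies with a small multiple $\eta$ of $\eta_1$. Let $u$ be as in Theorem~\ref{T:main}. Put $\tau(t)=t$ if $T^*=\infty$, and $\tau(t)=T^*-t$ otherwise. In the latter case, $w(t)$ has a weak limit $w^*$ as $t\to T^*$, because $w_t$ is bounded in $H^{-1}_{\rm loc}$.

\begin{lemma}\label{L:ss}
If $t_n\to T^*$, $|s_n|\to\infty$, and $e^{2s_n}\gtrsim\tau(t_n)$, then $w(t_n,\cdot+s_n)\rightharpoonup0$ in $H^1$.
\end{lemma}

\begin{proof}
Rescale by $e^{s_n}$, about the time $0$ if $T^*=\infty$ and about $T^*$ otherwise. The times $t_n$ are mapped to a bounded set. A subsequence converges, locally uniformly, to a weak solution $w_\infty\in L^\infty_tH^1$ with $w_\infty(0)=0$. Let $\chi$ equal $1$ for $s\le0$ and $0$ for $s\ge1$. Then
$$\Bigl|\frac d{dt}\int\chi(s-S)|w_\infty|^2e^{2s}\,ds\Bigr|\lesssim\int_S^{S+1}|w_\infty||\partial_sw_\infty|\,ds.$$
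Integrate in time and let $S\to\infty$. Dominated convergence gives $w_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textbf{Step 1:} Integrability of $\zeta$.

For $t$ near $T^*$, we have $N_1(z_L(t))\le\eta$ for all $L$ if $T^*=\infty$, and for all $L$ below a fixed $L_1$ if $T^*<\infty$. Indeed, by Theorem~\ref{T:large}, a sequence of exceptions would satisfy $L_n^2\gtrsim\tau(t_n)$, contrary to Lemma~\ref{L:ss}. Proposition~\ref{P:mor} now gives, for some $t_1<T^*$,
\begin{equation}\label{diss}
\int_{t_1}^{T^*}\|\zeta(t)\|_{H^{-3/4}}^2\,dt<\infty.
\end{equation}

\textbf{Step 2:} Extracting the radiation.

Let $H_\nu=e^{-2s}(\nu^2-\partial_s^2)$; this is $\ld$ in the variable $w$. By \eqref{lin} and \eqref{diss}, $e^{itH_3}Y(t)$ converges in $H^1$ as $t\to T^*$.

If $T^*<\infty$, it follows that $Z[w(t)]\to Z[w^*]$ in $H^{-1}$. We set $w_{\rm rad}=w^*$.

If $T^*=\infty$, then $Y=Y_0+o(1)$ in $H^1$, where $Y_0$ is a free wave on $\R^2$ of angular momentum three. Suppose its Fourier transform is in $C_c^\infty(\R^2\setminus\{0\})$. Then nonstationary phase gives $\|Y_0\|_{L^2_s}\lesssim t^{-1}$ and $\|(H_3-H_\nu)Y_0\|_{H^1}\lesssim t^{-2}$. By Cook's method and density, in general $\|Y_0\|_2\to0$ and there is a linear solution $w_{\rm rad}=e^{-itH_\nu}w^*$ with $w_{\rm rad}+Y_0\to0$ in $H^1$. Since $Z[w]=(9-\partial_s^2)Y$, we get $Z[w]-Z[w_{\rm rad}]\to0$ in $H^{-1}$.

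Let $\omega=w-w_{\rm rad}$. If $T^*=\infty$, then $w_{\rm rad}\to0$ in $L^2\cap L^\infty$. If $T^*<\infty$, then $\omega\to0$ locally uniformly. In both cases $f(w)-f(w_{\rm rad})-f(\omega)\to0$ in $L^2$, and so
\begin{equation}\label{PS}
Z[\omega(t)]\to0\quad\text{in }H^{-1}\text{ as }t\to T^*.
\end{equation}

\textbf{Step 3:} Decomposition into bubbles.

For a function $y(s)$, let $H=|y'|^2-\nu^2|y|^2+\frac13|y|^6$ and $J=\Im(\bar yy')$. Then
\begin{equation}\label{HJ}
H'=2\Re(\bar y'Z[y])\qtq{and}J'=\Im(\bar yZ[y]).
\end{equation}
So $H=J=0$ for any $H^1$ solution of $Z[y]=0$. The nonzero solutions are therefore $e^{i\theta}W(\cdot-s_0)$.

Let $t_n\to T^*$. If $\|\omega(t_n)\|_\infty\to0$, then pairing \eqref{PS} with $\omega(t_n)$ gives $\omega(t_n)\to0$ in $H^1$. Otherwise, translates of a subsequence converge weakly to some $e^{i\theta}W$. Subtracting this bubble preserves \eqref{PS} and lowers the squared $H^1$ norm by $\|W\|_{H^1}^2+o(1)$. After finitely many steps, $\omega(t_n)$ is written as a sum of mutually diverging bubbles, plus $o(1)$ in $H^1$. As $\|\omega(t)\|_{H^1}$ is continuous in $t$, the number $\iota$ of bubbles does not depend on the sequence. By Lemma~\ref{L:ss}, and since $\omega\rightharpoonup0$ when $T^*<\infty$, each bubble center $s_n$ obeys $e^{2s_n}=o(\tau(t_n))$.

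\textbf{Step 4:} There is at most one bubble.

Suppose $\iota\ge2$. By \eqref{diss}, we can choose $t_n\to T^*$ with $\tau(t_n)\|\zeta(t_n)\|_{H^{-3/4}}^2\to0$. Translate in $s$ so that the rightmost bubble is centered at $0$, and let $y$ be as in \eqref{ydef}. By \eqref{Zy},
$$\|e^{-s}Y\|_{H^1}+\|e^{-s}Z[y]\|_2\to0.$$
In particular, on $s\le0$ the function $y$ is uniformly close to the sum of the bubbles, and so $|y|^4\le4\nu^2$ there. Hence $\mathsf E=|y'|+\nu|y|$ obeys $|\mathsf E'|\le3\nu\mathsf E+|Z[y]|$. By Gronwall's inequality from $s=0$,
$$\mathsf E(s)\gtrsim_\nu e^{3\nu s}\qtq{for}s\le0.$$
Integrating \eqref{HJ} from $-\infty$ and using $6\nu\le1$, we get $|H|+|J|=o(e^s)=o(\mathsf E^2)$, uniformly on $s\le0$.

Consider a point between the two rightmost bubbles at which $|y|$ is minimal. There $|y|\to0$ and $\Re(\bar yy')=0$. Consequently,
$$|y||y'|=|J|=o(\mathsf E^2)\qtq{and}|y'|^2-\nu^2|y|^2=o(\mathsf E^2).$$
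Together these give $\mathsf E^2=o(\mathsf E^2)$, which is absurd.

Thus $\iota\le1$. Since every sequence $t_n\to T^*$ has a subsequence along which the decomposition holds, the theorem follows.
\end{proof}

\end{document}
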